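\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\as}{\underline S}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\avg}{avg}

\title{Sharp stability of the $K$-energy and the weak pseudo-Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that if a K\"ahler class contains a constant scalar curvature K\"ahler (cscK) metric, then the $K$-energy is comparable, with no additive error, to the relative entropy with respect to the nearest cscK metric. This is the sharp quantitative form of the properness of the $K$-energy. The proof rests on a smoothing theorem. On any compact K\"ahler manifold, the pseudo-Calabi flow can be started from every potential of finite energy, and at positive times all its derivatives are bounded in terms of the initial energy alone. As a consequence, metrics of almost constant scalar curvature are close to cscK metrics, at the optimal rate.
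\end{abstract}
\maketitle

\section{Introduction}
Let $(M,\om)$ be a compact K\"ahler manifold of complex dimension $n\ge2$ and volume one, and let $\cH$ be its space of K\"ahler potentials. The critical points of Mabuchi's $K$-energy $\nu$ are the cscK metrics in $[\om]$. We denote the set of them by $\cC$. Suppose that $\om\in\cC$. Berman--Berndtsson \cite{BB} proved that $\cC$ is the set of minimizers of $\nu$ and is a single orbit of $\Aut_0(M)$. Berman--Darvas--Lu \cite{BDL}, building on Darvas--Rubinstein \cite{DR}, proved the properness predicted by Tian:
\begin{equation}\label{proper}
\nu(\vphi)\ge c\inf_{\om'\in\cC}I(\om',\om_\vphi)-C,
\end{equation}
where $I$ is Aubin's functional. The converse is due to Chen--Cheng \cite{CC}.

Because of the additive constant, \eqref{proper} says nothing about metrics of small $K$-energy. The quantitative stability problem asks how close such a metric must be to $\cC$, and in which sense. For the Sobolev inequality this problem was solved by Bianchi--Egnell \cite{BE}, and for the Yamabe energy it was studied by Engelstein--Neumayer--Spolaor \cite{ENS}. On the two-sphere it is the stability problem for the logarithmic Hardy--Littlewood--Sobolev inequality, treated by Carlen \cite{Ca} and Andreasson--Berman--Svensson \cite{ABS}. We know of no such result for cscK metrics in higher dimensions. Set
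\[
\Ent_\cC(\vphi)=\inf_{\om'\in\cC}\int_M\log\frac{\om_\vphi^n}{\om'^n}\,\om_\vphi^n .
\]
Our first result is the following.

\begin{thm}\label{stab}
Assume that $\om$ is cscK. There is a constant $C=C(M,\om)$ such that for all $\vphi\in\cH$,
\[
C^{-1}\Ent_\cC(\vphi)\le\nu(\vphi)\le C\Ent_\cC(\vphi),\qquad
\inf_{\om'\in\cC}I(\om',\om_\vphi)\le C\nu(\vphi).
\]
\end{thm}

The first estimate is two-sided, so it cannot be improved except in the constant. The second removes the additive constant from \eqref{proper}. There is a similar statement for almost critical points. Let $S_\vphi$ be the scalar curvature of $\om_\vphi$ and $\as$ its average.

\begin{cor}\label{almost}
Assume that $\om$ is cscK. There are $\eps_0,C>0$ such that every $\vphi\in\cH$ with $\|S_\vphi-\as\|_\infty\le\eps_0$ satisfies $\Ent_\cC(\vphi)\le C\|S_\vphi-\as\|_\infty^2$.
\end{cor}

A Taylor expansion, or the {\L}ojasiewicz--Simon inequality, applies only near $\cC$ in a strong topology. A metric of small $K$-energy need not be near $\cC$ in such a topology. We move it there by the pseudo-Calabi flow of Chen--Zheng \cite{CZ},
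\begin{equation}\label{PCF}
\frac{\partial\vphi}{\partial t}=F+P,\qquad F=\log\frac{\om_\vphi^n}{\om^n},\qquad
\Delta_\vphi P=\as-\tr_{\om_\vphi}\Ric(\om),\quad\int_MP\,\om_\vphi^n=0 .
\end{equation}
In the canonical class it is the K\"ahler--Ricci flow. For our purpose the estimates along the flow must not depend on any derivative of the initial potential.

For the K\"ahler--Ricci flow, such smoothing estimates come from the comparison principle; see Song--Tian \cite{ST} and Guedj--Zeriahi \cite{GZ}. In \eqref{PCF} the term $P$ is nonlocal, and this principle is not available. Chen--Zheng \cite{CZ} started the flow from $C^{2,\gamma}$ potentials and proved its stability near a cscK metric. Cheng--Tian \cite{CT} started it from potentials whose volume form is uniformly close to a smooth one. Tian--Zheng \cite{TZ} proved long time existence and convergence for smooth invariant data on toric manifolds. Our second result allows every point of the metric completion $(\cE^1,d_1)$ of $\cH$ as initial datum. Such potentials may be unbounded and may have singular Monge--Amp\`ere measure.

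\begin{thm}\label{weak}
Let $(M,\om)$ be any compact K\"ahler manifold and $\vphi_0\in\cE^1$. There is a smooth solution $\vphi(t)$ of \eqref{PCF} on $M\times(0,\infty)$ with $d_1(\vphi(t),\vphi_0)\to0$ as $t\to0$. It has the following properties.
\begin{enumerate}
\item[(i)] For each $t>0$, all derivatives of $\om_{\vphi(t)}$ and of its inverse are bounded in terms of $(M,\om)$, $t$, their order, and an upper bound for $J(\vphi_0)$. For $t\le1$ we have $F\le Ct^{-n-1}$.
\item[(ii)] If $\cC\ne\emptyset$, then $\om_{\vphi(t)}$ converges exponentially in every $C^l$ to a cscK metric.
\end{enumerate}
\end{thm}

The case of smooth $\vphi_0$ is the statement of \cite[Conjecture 8.3, Question 8.5]{CZ}. Theorem \ref{stab} needs the uniformity in (i). We do not prove that the solution is unique when $\vphi_0$ is singular, and our constants are not explicit.

We now sketch the proofs. The scheme is the one introduced by Zheng \cite{Zh} for the stability of the K\"ahler--Ricci flow. One projects the flow to the orbit of critical metrics, pulls it back by the corresponding holomorphic transformation, and restarts it. The monotone energy controls each new initial datum, and smoothing turns this weak control into smooth control. In \cite{Zh} this is done in a small neighborhood of the critical metric. Theorem \ref{weak}(i) lets us do it on a whole sublevel set of $\nu$. We obtain a uniform exponential decay of $\nu$, and so the length of a flow line is at most $C\sqrt\nu$. This last step is modelled on Otto--Villani \cite{OV}.

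The smoothing estimate has two parts. First, we bound $P$ by a power of $\max F$ that is smaller than one, with a constant depending only on the energy. This lets the maximum principle close. The auxiliary Monge--Amp\`ere equations used here follow ideas of Chen--Cheng \cite{CC}, Guo--Phong--Sturm \cite{GPS} and Guedj--Lu \cite{GL}.

Second, we pass from a bound for $F$ to higher derivatives. Cheng--Tian \cite{CT} did this assuming a modulus of continuity for $P$. They identified the missing ingredient as a complex version of the estimate of Caffarelli--Guti\'errez \cite{CG}. We prove a substitute for it, Theorem \ref{hardy}, by comparing $\om_\vphi$ at each scale with a metric whose Ricci curvature is bounded below.

The paper is organized as follows. Section \ref{Bg} collects known results. Sections \ref{Vol}, \ref{Lin} and \ref{High} contain the a priori estimates. Section \ref{EC} treats the convergence, and Section \ref{WF} proves Theorem \ref{weak}. In Section \ref{SS} we prove Theorem \ref{stab} and Corollary \ref{almost}.

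\section{Notations and basic results}\label{Bg}
For a K\"ahler form $\alpha$ we write $\Delta_\alpha=\tr_\alpha\ddc$ and $|\nabla f|^2_\alpha=\alpha^{i\bar j}f_if_{\bar j}$. The norm $\|\cdot\|$ is the supremum norm. For $\vphi\in\cH$ we put
\[
\om_\vphi=\om+\ddc\vphi,\qquad \Delta_\vphi=\Delta_{\om_\vphi},\qquad\Lambda=\tr_{\om_\vphi}\om,\qquad T=\tr_\om\om_\vphi,
\]
and define $F$ and $P$ by \eqref{PCF}. We fix $A\ge1$ with $-A\om\le\Ric(\om)\le A\om$. Constants may always depend on $(M,\om)$ and may change from line to line.

The functional $E$ is defined by $E(0)=0$ and $\delta E=\int\delta\vphi\,\om_\vphi^n$. It is concave on line segments. Aubin's functionals are $J(\vphi)=\int\vphi\,\om^n-E(\vphi)$ and
\[
I(\vphi)=I(\om,\om_\vphi)=\int\vphi\,(\om^n-\om_\vphi^n)=\sum_{j=0}^{n-1}\int\sqrt{-1}\partial\vphi\wedge\bar\partial\vphi\wedge\om^j\wedge\om_\vphi^{n-1-j}.
\]
They satisfy $\frac1{n+1}I\le J\le\frac n{n+1}I$. Since $s\frac d{ds}J(s\vphi)=I(s\vphi)$, it follows that $J(s\vphi)\le s^{1+1/n}J(\vphi)$ for $0\le s\le1$. The $K$-energy is $\nu=\Ent+\cJ$, where $\Ent(\vphi)=\int F\om_\vphi^n\ge0$ and
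\begin{equation}\label{cJ}
\cJ(\vphi)=\int_0^1\!\!\int\vphi\,\big(\as\,\om_{s\vphi}^n-n\Ric(\om)\wedge\om_{s\vphi}^{n-1}\big)\,ds .
\end{equation}

We have $\Delta_\vphi(F+P)=\as-S_\vphi$. Hence the flow of metrics commutes with pull-back by $\Aut_0(M)$, and
\[
\cD(\vphi)=\int|\nabla(F+P)|^2_{\om_\vphi}\om_\vphi^n
\]
is invariant under $\Aut_0(M)$ and vanishes exactly on $\cC$. With $\Box=\partial_t-\Delta_\vphi$, along the flow we have
\begin{equation}\label{evol}
\frac{d\nu}{dt}=-\cD,\quad\frac{dE}{dt}=\Ent,\quad\Box F=\as-\tr_{\om_\vphi}\Ric(\om),\quad\Box\vphi=F+P-n+\Lambda .
\end{equation}

\begin{thm}[Chen--Zheng \cite{CZ}]\label{short}
Every $\vphi_0\in\cH$ is the initial value of a unique smooth solution of \eqref{PCF} on a maximal interval $[0,t_*)$, $t_*>0$.
\end{thm}

\begin{thm}[Aubin, Yau \cite{Ya}, Ko{\l}odziej \cite{Ko}, Chen--He \cite{CH}, Wang \cite{Wa}]\label{MA}
\leavevmode
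\begin{enumerate}
\item[(i)] For smooth $f$, the equation $\om_\psi^n=e^{\lambda\psi+f}\om^n$ has a solution $\psi\in\cH$ if $\lambda>0$, and also if $\lambda=0$ and $\int e^f\om^n=1$.
\item[(ii)] For $\vphi\in\cH$, $\osc\vphi$ is bounded in terms of $\|e^F\|_{L^2(\om)}$.
\item[(iii)] If $p>2n$, then $\vphi-\sup\vphi$ is bounded in $C^{2,\gamma}$, for some $\gamma>0$, in terms of $p$ and $\|F\|_{W^{1,p}(\om)}$.
\end{enumerate}
\end{thm}

\begin{thm}[Tian \cite{Ti}, Di Nezza--Guedj--Lu \cite{DGL}]\label{MT}
There are $c,C>0$ such that for $\vphi\in\cH$ with $\sup\vphi=-1$,
\[
\int e^{-c\vphi}\om^n\le C,\qquad\int\exp\Big(c\,\Big(\int|\vphi|\,\om_\vphi^n\Big)^{-1/n}|\vphi|^{1+1/n}\Big)\om^n\le C .
\]
\end{thm}
In particular, if $\sup\vphi=0$, then $\int|\vphi|\om^n\le C$ and $\int|\vphi|\om_\vphi^n\le I(\vphi)+C$.

Every $\om$-plurisubharmonic function is a decreasing limit of elements of $\cH$ \cite{BK}. The functional $E$ extends to such functions. The extension is continuous along decreasing sequences and upper semicontinuous in $L^1$. One sets $\cE^1=\{E>-\infty\}$.

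\begin{thm}[Darvas \cite{Da}]\label{d1}
$\cE^1$ is the completion of $\cH$ for the metric $d_1$. Convergence in $d_1$ is equivalent to convergence in $L^1$ together with convergence of $E$. If $\vphi\le\psi$, then $d_1(\vphi,\psi)=E(\psi)-E(\vphi)$. Moreover, $d_1(0,\vphi)\le C\int|\vphi|(\om^n+\om_\vphi^n)$.
\end{thm}

\begin{thm}[Berman--Berndtsson \cite{BB}, Berman--Darvas--Lu \cite{BDL}]\label{BB}
Assume that $\om\in\cC$.
\begin{enumerate}
\item[(i)] $\nu$ is nonnegative and $\Aut_0(M)$-invariant. Its zero set is $\cC$, which is the orbit of $\om$.
\item[(ii)] For every $\vphi\in\cH$ there is $g\in\Aut_0(M)$ with $I(\om,g^*\om_\vphi)\le C(1+\nu(\vphi))$.
\item[(iii)] $\nu(\vphi)\le d_1(0,\vphi)\,\|S_\vphi-\as\|$ for all $\vphi\in\cH$.
\end{enumerate}
\end{thm}
Part (iii) combines the convexity and the slope inequality of \cite{BB} with the formula $d_1=\int|\dot u_0|\,\om_{u_0}^n$ for the length of a weak geodesic $u_s$, proved in \cite{Da}.

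\section{Estimate of the volume form}\label{Vol}
Put $\theta=\frac n{n+1}$. Note that $\max F\ge0$.

\begin{lem}\label{osc}
\leavevmode
\begin{enumerate}
\item[(i)] If $\vphi,\psi\in\cH$, $\sup\psi=0$ and $\om_\psi^n\le\frac32\om_\vphi^n$, then $I(\psi)+\int|\psi|\om_\vphi^n\le C(1+I(\vphi))$.
\item[(ii)] If $I(\psi)\le N$ and $\om_\psi^n\le e^k\om^n$, then $\osc\psi\le C_N(1+k)^\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Concavity gives $E(s\psi)\le E(\vphi)+\int(s\psi-\vphi)\om_\vphi^n$. For $0<s\le1$ this yields
\[
\int|\psi|\om_\vphi^n\le s^{-1}\big(J(s\psi)+(I-J)(\vphi)\big)+C\le s^{1/n}I(\psi)+s^{-1}I(\vphi)+C .
\]
Since $I(\psi)\le\int|\psi|\om_\psi^n\le\frac32\int|\psi|\om_\vphi^n$, it suffices to take $s=3^{-n}$.

(ii) Normalize $\sup\psi=-1$. By Theorem \ref{MT} there is $c_N>0$ such that $f=\exp(c_N|\psi|^{1+1/n})$ has bounded $L^2$ norm. Solve $\om_u^n=af\om^n$, where $a=(\int f\om^n)^{-1}\in[C^{-1},1]$. Then $\osc u\le C$ by Theorem \ref{MA}. At a minimum point $x$ of $\psi-u$ we have $\om_u^n\le\om_\psi^n$. So $af(x)\le e^k$, and $|\psi(x)|\le C_N(1+k)^\theta$. Finally $\inf\psi\ge\psi(x)-\osc u$.
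\end{proof}

\begin{lem}\label{Pbound}
For every $\vphi\in\cH$ we have $\int|P|\om^n\le C(1+I(\vphi))$. If $I(\vphi)\le N$, then
\[
\|P\|+\osc\vphi\le C_N(1+\max F)^\theta .
\]
\end{lem}
\begin{proof}
Normalize $\sup\vphi=0$ and let $\mu=\om_\vphi^n$. Let $m$ be a median of $P$ with respect to $\mu$. Fix $b$ with $nb\big((3/2)^{1/n}-1\big)>|\as|+nA$, and put
\[
v_\pm=\pm P-(A+b)\vphi,\qquad m_\pm=\pm m+8(A+b)\int|\vphi|\,d\mu .
\]
By Chebyshev's inequality, $\mu\{v_\pm>m_\pm\}\le\frac12+\frac18$. Since $\frac32\cdot\frac58<1$, there is a smooth function $0<f_\pm\le\frac32$ with $\int f_\pm d\mu=1$ and $f_\pm=\frac32$ on $\{v_\pm\ge m_\pm+1\}$. Solve $\om_{\psi_\pm}^n=f_\pm\mu$ with $\sup\psi_\pm=0$. On $\{v_\pm\ge m_\pm+1\}$ the arithmetic-geometric mean inequality gives
\[
\Delta_\vphi(v_\pm+b\psi_\pm)\ge-|\as|-n(A+b)+b\tr_{\om_\vphi}\om_{\psi_\pm}>0 .
\]
So the maximum of $v_\pm+b\psi_\pm$ is attained outside this set, and is at most $m_\pm+1$. Therefore
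\[
\pm(P-m)\le C(1+I(\vphi))+b|\psi_\pm| .
\]
Integrating against $\mu$ and using Lemma \ref{osc}(i), we get $|m|\le C(1+I(\vphi))$. Hence $\pm P\le C(1+I(\vphi))+b|\psi_\pm|$. The first claim follows by integrating against $\om^n$. The second follows from Lemma \ref{osc} applied to $\psi_\pm$ and $\vphi$.
\end{proof}

\begin{prop}\label{C0}
Let $\vphi(t)$ be a smooth solution of \eqref{PCF} on $[0,t_*)$ with $J(\vphi(0))\le N$. Then
\begin{equation}\label{Jgrowth}
1+J(\vphi(t))\le e^{Ct}(1+N).
\end{equation}
For $t\le1$ we have $F\le C_Nt^{-n-1}$. For $0<\delta\le t\le1$ we have $\|F\|+\|P\|+\osc\vphi\le C(N,\delta)$.
\end{prop}
\begin{proof}
Jensen's inequality gives $\int F\om^n\le0$. So $\frac{dJ}{dt}=\int(F+P)\om^n-\Ent\le C(1+J)$ by Lemma \ref{Pbound}. This proves \eqref{Jgrowth}.

Let $0\le s<t\le1$ and $k=1+\max_{M\times[s,t]}F$. On $[s,t]$ we have $\|P\|+\osc\vphi\le C_Nk^\theta$. At a maximum point of $\vphi$ we have $F\le0$, so $\max\vphi$ increases at a rate at most $\|P\|$. Since $E$ is nondecreasing, $\max\vphi(\tau)\ge\min\vphi(s)$ for $\tau\ge s$. Thus $\tilde\vphi=\vphi-\max\vphi(s)$ satisfies $|\tilde\vphi|\le C_Nk^\theta$ on $[s,t]$.

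Consider $U=(\tau-s)F-(A+1)\tilde\vphi$ for $\tau\in[s,t]$. By \eqref{evol},
\[
\Box U\le-AF-(A+1)P+C .
\]
At a maximum point of $U$, either $\tau=s$ or $F\le C_Nk^\theta$. In both cases $U\le C_Nk^\theta$. We conclude that
\[
(t-s)\big(1+\max F(t)\big)\le C_Nk^\theta .
\]
Fix $t_0<t_*$ with $t_0\le1$, and let $Q=\sup_{t\le t_0}t^{n+1}(1+\max F(t))$. This is finite. Taking $s=t/2$ and using $(n+1)\theta=n$, we get $Q\le C_NQ^\theta$. Hence $Q\le C_N$.

Now take $s=\delta/2$. Then $P$ and $\tilde\vphi$ are bounded by $C(N,\delta)$. Since $\Lambda\ge ne^{-F/n}$,
\[
\Box\big((\tau-s)F+(A+1)\tilde\vphi\big)\ge(A+2)F+\Lambda-C\ge-C .
\]
The minimum principle gives the lower bound of $F$ for $\tau\ge\delta$.
\end{proof}

\section{The linearized Monge--Amp\`ere operator}\label{Lin}
For $K\ge1$ let $\cH_K=\{\vphi\in\cH:\|\vphi\|\le K,\ \|F\|\le K\}$. The operators $\Delta_\vphi$, $\vphi\in\cH_K$, are not uniformly elliptic. We shall prove the following theorem in this section.

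\begin{thm}\label{hardy}
For all $K$ and $\eps>0$ there is $C=C(K,\eps)$ with the following property. Let $\vphi\in\cH_K$, and let $v$ be smooth with $\|v\|\le K$ and $|\Delta_\vphi v|\le K(1+\Lambda)$. Then for every smooth $w$,
\[
\int\big(|\nabla v|^2_{\om_\vphi}+\Lambda\big)w^2\om_\vphi^n\le\eps\int|\nabla w|^2_{\om_\vphi}\om_\vphi^n+C\int w^2\om_\vphi^n .
\]
\end{thm}

\subsection{Metrics with Ricci curvature bounded below}
For a K\"ahler form $\alpha$ let
\[
R_\alpha=(1-\Delta_\alpha)^{-1}=\int_0^\infty e^{-t}e^{t\Delta_\alpha}dt .
\]
This is a self-adjoint operator given by a probability kernel. Let $p_t$ be the heat kernel and $d_\alpha$ the distance.

Suppose that $\Ric(\alpha)\ge-\alpha$. The following facts are classical \cite{LY,SC}. Their constants depend only on $n$ and the radius $r$, and no lower bound for volumes is needed.
\begin{itemize}
\item The Bishop--Gromov inequality holds. In particular, balls of bounded radius are doubling, and the volume of $B(x,r)$ is at most $Ce^{Cr}$ times that of $B(x,1)$.
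\item On $B=B(x,r)$ we have Buser's inequality $\int_B|f-\avg_Bf|\le C_r\int_B|\nabla f|$.
\item For $t\le1$, the kernel $p_t$ has two-sided Gaussian bounds, and $\|\nabla e^{t\Delta}f\|\le Ct^{-1/2}\|f\|$. The integrated Li--Yau inequality gives $\int|\nabla_yp_t|^2/p_t\,dy\le C/t$.
\end{itemize}
We integrate in $t$, using the semigroup property for $t>1$. This gives
\begin{equation}\label{R1}
\|\nabla R_\alpha f\|\le C\|f\|,\quad R_\alpha\big(d_\alpha(x,\cdot)\big)(x)\le C,\quad\int_0^\infty\! e^{-t}\!\int|\nabla_yp_t(x,y)|\,dy\,dt\le C .
\end{equation}
In the same way, for every $\eps>0$ there are $r_\eps$ and $C_\eps$ such that
\begin{equation}\label{R2}
\avg_{B(x,r)}f\le C_rR_\alpha f(x)\ \ (f\ge0),\qquad R_\alpha f(x)\le\eps+C_\eps\avg_{B(x,r_\eps)}f\ \ (0\le f\le1).
\end{equation}

\begin{lem}\label{dist}
Let $\alpha_s$, $s\in[0,1]$, be a smooth family of K\"ahler forms with $\Ric(\alpha_s)\ge-\alpha_s$. Assume that
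\[
\partial_s\alpha_s=\ddc(R_{\alpha_s}f_s)+c_s\alpha_s,
\]
where the smooth functions $f_s$ and the constants $c_s$ are bounded by $N$. Then $d_{\alpha_0}\le C(d_{\alpha_1}+1)$ and $d_{\alpha_1}\le C(d_{\alpha_0}+1)$, with $C=C(n,N)$.
\end{lem}
\begin{proof}
Write $R_s=R_{\alpha_s}$ and $d_s=d_{\alpha_s}$. Let $f$ be smooth and $h=R_sf$. Then $\|\Delta h\|+\|\nabla h\|\le C\|f\|$. Bochner's formula gives
\[
|\ddc h|^2\le\Delta|\nabla h|^2+|\nabla h|^2-2\langle\nabla h,\nabla\Delta h\rangle .
\]
Apply $R_s$. The first two terms are bounded by $C\|f\|^2$, because $R_s\Delta=R_s-1$. So is the third, after integrating by parts against $p_t$ and using \eqref{R1}. Thus $R_s(|\ddc h|^2)\le C\|f\|^2$.

Differentiating $h-\Delta_{\alpha_s}h=f$ in $s$ gives
\[
\partial_sh=-R_s\big(\langle\ddc R_sf_s,\ddc h\rangle+c_s\Delta h\big).
\]
By the Cauchy--Schwarz inequality for the kernel of $R_s$, we get $\|\partial_sh\|\le C_1\|f\|$ with $C_1=C_1(n,N)$. Hence $\|R_sf-R_{s'}f\|\le C_1|s-s'|\,\|f\|$ for all continuous $f$.

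By \eqref{R1} there is $C_0$ such that $\|R_sf-f\|\le C_0$ whenever $f$ is $1$-Lipschitz for $d_s$. Fix $x$ and take $f=\min(d_s(x,\cdot),4C_0)$. If $|s-s'|\le1/(16C_1)$, then $\|R_{s'}f-f\|\le\frac54C_0$. The gradient bound for $R_{s'}f$ now gives
\[
f(z)=f(z)-f(x)\le\tfrac52C_0+CC_0\,d_{s'}(x,z).
\]
So there is $c>0$ such that $d_{s'}(x,z)\le c$ implies $d_s(x,z)<4C_0$. Subdividing geodesics, we get $d_s\le C(d_{s'}+1)$. The lemma follows after a bounded number of such steps.
\end{proof}

We next regularize potentials by a variant of the equation of Berman \cite{Be}. For $f\in\cH$ and $0<\sigma\le1/A$, let $\psi=\Psi_\sigma f\in\cH$ solve
\begin{equation}\label{approx}
u:=\log\frac{\om_\psi^n}{\om^n}=\frac{\psi-f}\sigma+Af,
\end{equation}
and put $\alpha(\sigma,f)=\om_\psi/\sigma$. Then
\[
\Ric(\om_\psi)=-\sigma^{-1}\om_\psi+(\sigma^{-1}-A)\om_f+(\Ric(\om)+A\om),
\]
so $\Ric(\alpha(\sigma,f))\ge-\alpha(\sigma,f)$. The maximum principle gives
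\begin{equation}\label{close}
\|\Psi_\sigma f-\Psi_\sigma f'\|\le\|f-f'\|,\qquad\|\Psi_\sigma\vphi-\vphi\|\le(1+A)K\sigma\quad(\vphi\in\cH_K).
\end{equation}
The solution depends smoothly on $(\sigma,f)$. Differentiating \eqref{approx} along a path gives
\begin{equation}\label{deriv}
\dot\psi=R_{\alpha(\sigma,f)}\big((1-A\sigma)\dot f+\dot\sigma(u-Af)\big).
\end{equation}

\begin{lem}\label{family}
Let $\vphi\in\cH_K$, $\psi=\Psi_\sigma\vphi$ and $\alpha=\alpha(\sigma,\vphi)$.
\begin{enumerate}
\item[(i)] $|\nabla\psi|_\alpha\le C(K)$.
\item[(ii)] Let $\delta\sigma\le\sigma'\le\sigma$, let $f\in\cH$ with $\|f-\vphi\|\le\sigma$, and put $\alpha'=\alpha(\sigma',f)$. Then, with $C=C(K,\delta)$,
\[
C^{-1}\om^n\le\sigma^n\alpha'^n\le C\om^n,\qquad d_{\alpha'}\le C(d_\alpha+1),\qquad d_\alpha\le C(d_{\alpha'}+1).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) The Chern--Lu inequality gives $\Delta_\alpha\log\tr_\alpha\om\ge-1-C_2\tr_\alpha\om$. Also $\Delta_\alpha\psi=n\sigma-\tr_\alpha\om$. The maximum principle for $\log\tr_\alpha\om-(C_2+1)\psi$ shows that $\tr_\alpha\om\le C$. So $\psi=R_\alpha(\psi-\Delta_\alpha\psi)$ is the image of a bounded function, and \eqref{R1} applies.

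(ii) The admissible pairs $(\sigma',f)$ form a convex set. On it $u$ is bounded, by \eqref{approx} and \eqref{close}. Along the segment from $(\sigma,\vphi)$ to $(\sigma',f)$, formula \eqref{deriv} shows that the hypothesis of Lemma \ref{dist} holds.
\end{proof}

\subsection{The resolvent of $\om_\vphi$}
Fix $K$. Consider any sequences $\vphi_i\in\cH_K$, $\sigma_i\in(0,1/A]$ and $x_i\in M$. We often omit the index $i$, and write
\[
\psi=\Psi_\sigma\vphi,\qquad\alpha=\om_\psi/\sigma,\qquad\beta=\om_\vphi/\sigma,\qquad G=R_\beta=(1-\sigma\Delta_\vphi)^{-1}.
\]
Let $B_r$ be the $\alpha$-ball of radius $r$ about $x_i$.

A uniformly bounded sequence of measurable functions $\eta_i$ is called \emph{negligible} if $\avg_{B_r}|\eta_i|\to0$ for every fixed $r$. It does not matter whether we average with respect to $\om^n$, $\alpha^n$ or $\beta^n$. By doubling, the notion does not change if the $x_i$ are moved by a bounded $\alpha$-distance. By Lemma \ref{family}(ii) and doubling, it does not change if $\alpha$ is replaced by $\alpha'$, with $\delta$ fixed.

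\begin{prop}\label{equiv}
Let $0\le\eta_i\le1$. If $\eta_i$ is negligible, then $G\eta_i(x_i)\to0$. For smooth $\eta_i$ the converse also holds.
\end{prop}
\begin{proof}
\emph{Step 1.} Assume that $\eta$ is negligible. By approximation we may take $\eta$ smooth. Solve
\[
\om_{\vphi'}^n=e^{\eta-b}\om_\vphi^n,\qquad b=(\vphi-\vphi')/\sigma .
\]
The maximum principle gives $0\le b\le1$, so $\vphi'\in\cH_{K+1}$. Put $\beta'=\om_{\vphi'}/\sigma$. The concavity of $\log\det$ gives $\eta-b\le-\Delta_\beta b$ and $b-\eta\le\Delta_{\beta'}b$. Hence
\begin{equation}\label{sandwich}
G\eta\le b\le R_{\beta'}\eta .
\end{equation}

\emph{Step 2.} We show that $b$ is negligible, by the entropy argument of Nash \cite{Na}. In this step gradients are taken with respect to $\beta'$, and integrals with respect to $m=\om_{\vphi'}^n$. Fix $r\ge1$, and set
\[
\rho_0=1_{B_r}/m(B_r),\quad\rho=R_{\beta'}\rho_0,\quad d=d_\alpha(x_i,\cdot),\quad D=\int d\,\rho,\quad Q=\int\frac{|\nabla\rho|^2}\rho .
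\]
We have $\Delta_{\beta'}\rho=\rho-\rho_0$ and $0<\rho\le1/m(B_r)$. The function $u'=(\psi-\vphi')/\sigma$ is bounded, and $\tr_{\beta'}\alpha=n+\Delta_{\beta'}u'$. Therefore
\[
\int|\nabla d|^2\rho\le C\int\rho\tr_{\beta'}\alpha=C\Big(n+\int u'(\rho-\rho_0)\Big)\le C .
\]
It follows that $D\le r-\int\langle\nabla d,\nabla\rho\rangle\le r+C\sqrt Q$.

By volume comparison there is $a$ with $\int e^{-ad}\le Cm(B_r)$. Jensen's inequality then gives
\[
Q=\int(\rho_0-\rho)\log\rho\le-\log m(B_r)-\int\rho\log\rho\le aD+C .
\]
Thus $D\le C_r$. By \eqref{sandwich} and self-adjointness, for every $r'$,
\[
\frac1{m(B_r)}\int_{B_r}b\le\int\eta\rho\le\frac1{m(B_r)}\int_{B_{r'}}\eta+\frac{C_r}{r'} .
\]
Let $i\to\infty$ and then $r'\to\infty$. This shows that $b$ is negligible.

\emph{Step 3.} We show that $b(x_i)\to0$. Fix $\delta\in(0,1)$, and put $\sigma'=\delta\sigma$ and $f_s=\vphi-s\sigma b\in\cH$. By \eqref{close} and \eqref{deriv},
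\[
b\le\frac{\Psi_{\sigma'}\vphi-\Psi_{\sigma'}\vphi'}\sigma+C\delta\le\int_0^1R_{\alpha(\sigma',f_s)}b\,ds+C\delta,
\]
where $C$ does not depend on $\delta$. By Step 2, Lemma \ref{family}(ii) and \eqref{R2}, the integrand at $x_i$ tends to zero uniformly in $s$. Since $\delta$ is arbitrary, $b(x_i)\to0$. With \eqref{sandwich}, this proves the first assertion.

The sequences were arbitrary, so we obtain two consequences. First, if $\eta$ is negligible, then $\sup_{B_r}G\eta\to0$ for each $r$. Second, there is $r_1=r_1(K)$ such that
\begin{equation}\label{tight}
G\big(1_{M\setminus B(y,r_1)}\big)(y)\le\tfrac14\quad\text{for all }\vphi,\sigma,y .
\end{equation}
Indeed, the functions $1_{M\setminus B_{r_i}}$ are negligible whenever $r_i\to\infty$.

\emph{Step 4.} Conversely, let $w=G\eta$ and assume that $w(x_i)\to0$. We may assume $w>0$. It suffices to prove that $\eta$ is negligible along a subsequence.

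We have $e^{t\Delta_\beta}w\le\min(e^tw,1)$, so $Gw\le tw+e^{-t}$ for every $t>0$. Hence $Gw(x_i)\to0$. Choose $\eps_i\to0$ with $G(1_{\{w\le\eps_i\}})(x_i)\to1$. By the first assertion, $1_{\{w\le\eps_i\}}$ is not negligible. So, along a subsequence, the set $\{w\le\eps_i\}$ fills a fixed positive fraction of some ball $B_{r_0}$.

Fix $r\ge r_0$, and let $\zeta_0=G(1_{B_{r+r_1}})$. By \eqref{tight}, $\zeta_0\ge\frac34$ on $B_r$ and $\zeta_0\le\frac14$ outside $B_{r+2r_1}$. In this step we integrate with respect to $\mu=\om_\vphi^n$. For $\zeta=(\zeta_0-\frac12)_+$ we have
\[
\int|\nabla\zeta|^2_\beta=-\int\zeta\,\Delta_\beta\zeta_0\le\mu(B_{r+2r_1})\le C_r\,\mu(B_r).
\]
We test the inequality $\Delta_\beta\log w\le1-|\nabla\log w|_\beta^2$ against $\zeta^2$, as in Moser's proof of the Harnack inequality. This gives $\avg_{B_r}|\nabla\log w|_\beta^2\le C_r$.

Next, $\tr_\alpha\beta=n-\Delta_\alpha\big((\psi-\vphi)/\sigma\big)$. So $R_\alpha(\tr_\alpha\beta)\le C$, and $\avg_{B_r}\tr_\alpha\beta\le C_r$ by \eqref{R2}. Since $|\nabla f|_\alpha^2\le\tr_\alpha\beta\,|\nabla f|^2_\beta$, we get $\avg_{B_r}|\nabla\log w|_\alpha\le C_r$.

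By Buser's inequality, $\log w$ has bounded mean oscillation on $B_r$. It tends to $-\infty$ on a fixed fraction of $B_r$. So its mean tends to $-\infty$, and $\avg_{B_r}w\to0$. Thus $w$ is negligible. Finally,
\[
\int_{B_r}\eta\le\frac43\int\eta\,\zeta_0=\frac43\int_{B_{r+r_1}}w,
\]
so $\eta$ is negligible.
\end{proof}

\subsection{Proof of Theorem \ref{hardy}}
Here gradients are taken with respect to $\om_\vphi$. Put $G_\sigma=(1-\sigma\Delta_\vphi)^{-1}$, $W=|\nabla v|^2+\Lambda$ and
\[
z_\sigma=\sigma G_\sigma W=\int_0^\infty e^{-t/\sigma}e^{t\Delta_\vphi}W\,dt .
\]
We claim that $\|z_\sigma\|\to0$ as $\sigma\to0$, uniformly in $\vphi$ and $v$.

The claim implies the theorem. If $z_\sigma\le\eps/2$, then $U=\eps/2+z_\sigma$ satisfies $-\Delta_\vphi U/U\ge W/\eps-1/\sigma$. It remains to use the inequality $\int(-\Delta_\vphi U/U)w^2\om_\vphi^n\le\int|\nabla w|^2\om_\vphi^n$, which follows by integration by parts.

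Suppose that the claim fails. Then there are $\vphi_i$, $v_i$, $x_i$ and $\tau_i\to0$ with $z_{\tau_i}(x_i)\ge c>0$. Since $z_\sigma$ increases with $\sigma$, it suffices to find $\sigma_i\ge\tau_i$ with $z_{\sigma_i}(x_i)\to0$.

The three functions
\[
v^0=K-\vphi,\qquad v^\pm=\pm v-K\vphi+K+K^2
\]
are nonnegative and bounded, and they satisfy $\Delta_\vphi v^a\ge-C$. Hence
\begin{equation}\label{sub}
v^a\le G_\sigma v^a+C\sigma .
\end{equation}
Let $Q=\sum_a(v^a)^2$. The function $\sigma\mapsto G_\sigma Q(x_i)$ is bounded, and $\sigma\partial_\sigma G_\sigma=G_\sigma^2-G_\sigma$. So there is $\sigma_i\in[\tau_i,\sqrt{\tau_i}]$ with
\[
G_{\sigma_i}(G_{\sigma_i}Q-Q)(x_i)\le C/|\log\tau_i| .
\]
We use this $\sigma_i$ in the preceding subsection. By \eqref{sub},
\[
0\le Z(y):=\sum_aG\big((v^a-v^a(y))^2\big)(y)\le(GQ-Q)(y)+C\sigma .
\]
Hence $GZ(x_i)\to0$, and $Z$ is negligible by Proposition \ref{equiv}. Choose $y_i\in B_1$ with $Z(y_i)\to0$. Proposition \ref{equiv}, applied at $y_i$, shows that each $v^a-v^a(y_i)$ is negligible.

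In particular $\vphi-\vphi(y_i)$ is negligible. Now $\|\psi-\vphi\|\le C\sigma\to0$, and $|\nabla\psi|_\alpha\le C$ by Lemma \ref{family}(i). By doubling, $\osc_{B_r}\vphi\to0$ for each $r$. By \eqref{sub} and Proposition \ref{equiv}, we also have $v^\pm\le v^\pm(y_i)+o(1)$ on $B_r$. Together these give $\osc_{B_r}v\to0$.

So $\vphi-\vphi(x_i)$ and $\tilde v=v-v(x_i)$ are negligible. At the point $x_i$ we conclude that
\[
\sigma G\Lambda=n\sigma+\vphi-G\vphi\to0,\qquad2\sigma G|\nabla v|^2=G(\tilde v^2)-2\sigma G(\tilde v\,\Delta_\vphi v)\to0 .
\]
Thus $z_{\sigma_i}(x_i)\to0$, which is a contradiction.\qed

\section{Higher order estimates and long time existence}\label{High}
The integral estimates in this section follow the scheme of \cite{CC,CT}, with Theorem \ref{hardy} in place of a continuity assumption on $P$.

\begin{prop}\label{smooth}
For smooth initial data the solution of \eqref{PCF} exists for all time. If $J(\vphi(0))\le N$ and $0<\delta\le t\le1$, then
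\[
\|\vphi(t)-\sup\vphi(t)\|_{C^l}\le C(N,\delta,l),\qquad\om_{\vphi(t)}\ge\om/C(N,\delta).
\]
\end{prop}
\begin{proof}
We first prove the estimates for $t<t_*$. By Proposition \ref{C0}, for $t\ge\delta/4$ we have $\vphi-\sup\vphi\in\cH_K$, and Theorem \ref{hardy} applies to $v=P$, with $K=K(N,\delta)$. Unless indicated, norms and integrals are taken with respect to $\om_\vphi$. Since $F$ is bounded, $\Lambda\ge c$, $T\le C\Lambda^{n-1}$ and $\Lambda\le CT^{n-1}$.

For a positive function $U$ put $W=Ue^{F^2}$ and $\ell=\log W$. Then $\Box(F^2)\le C\Lambda-2|\nabla F|^2$, and
\begin{align*}
\frac d{dt}\int W&=\int W\big(\Box\ell-|\nabla\ell|^2-\langle\nabla\ell,\nabla F+\nabla P\rangle\big)\\
&\le\int W\big(\Box\log U-\tfrac12|\nabla\ell|^2-|\nabla F|^2+|\nabla P|^2+C\Lambda\big).
\end{align*}
Suppose that for some quantity $Y$,
\begin{equation}\label{hyp}
\int W\,\Box\log U\le\int W\big(\tfrac14|\nabla\ell|^2+\tfrac12|\nabla F|^2+C|\nabla P|^2+C\Lambda\big)+Y .
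\end{equation}
Then Theorem \ref{hardy} with $w=\sqrt W$ gives
\begin{equation}\label{ode}
\frac d{dt}\int W\le-\int W\big(\tfrac12|\nabla F|^2+\Lambda\big)+C\int W+Y .
\end{equation}

\emph{Step 1.} Take $U=T^p$ with $p\ge1$. The Aubin--Yau inequality reads $\Delta_\vphi\log T\ge T^{-1}\Delta_\om F-C\Lambda$. Hence $\Box\log T\le T^{-1}\Delta_\om P+C\Lambda$. Integration by parts with respect to $\om$ gives
\[
\int WT^{-1}\Delta_\om P=-\int WT^{-1}\langle\nabla P,\nabla\ell-\nabla\log T+\nabla F\rangle_\om .
\]
We have $|\nabla f|_\om^2\le T|\nabla f|^2$ and $p\nabla\log T=\nabla\ell-2F\nabla F$. So the right side is at most $C\int W|\nabla P|(|\nabla\ell|+|\nabla F|)$, and \eqref{hyp} holds with $Y=0$.

Since $\Lambda\ge cW^\gamma$ with $\gamma=\frac1{p(n-1)}$, the function $Z=\int W$ satisfies $Z'\le-cZ^{1+\gamma}+CZ$. The first term is superlinear, so $Z$ is bounded for $t\ge\delta/2$ independently of its earlier values. Thus $T$ and $\Lambda$ are bounded in every $L^p$ for $t\ge\delta/2$.

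\emph{Step 2.} Let $q=|\nabla F|^2$ and take $U=(1+q)^p$ with $p\ge16K^2$. Put $f=\Box F$, so that $|f|\le C\Lambda$. Since $\partial_t\om_\vphi+\Ric(\om_\vphi)=\Ric(\om)+\ddc P$, Bochner's formula gives
\[
\Box q=-|\nabla\nabla F|^2-|\nabla\bar\nabla F|^2-(\Ric(\om)+\ddc P)(\nabla F,\bar\nabla F)+2\langle\nabla f,\nabla F\rangle .
\]
We have $\Box\log U=p\,\Box q/(1+q)+p|\nabla\log(1+q)|^2$, and
\[
p|\nabla\log(1+q)|^2=p^{-1}|\nabla\ell-2F\nabla F|^2\le\tfrac18|\nabla\ell|^2+\tfrac12|\nabla F|^2 .
\]
Set $H=(|\nabla\nabla F|^2+|\nabla\bar\nabla F|^2)/(1+q)$. The tensor $\nabla F\otimes\bar\nabla F/(1+q)$ has norm at most $1$, and its derivative has norm at most $C\sqrt H$. For the vector field $\nabla F/(1+q)$ the same bounds hold with an extra factor $(1+q)^{-1/2}$. Integrating by parts in the terms containing $\ddc P$ and $\nabla f$, we get
\[
\int W\frac{p\,\Box q}{1+q}\le\int W\Big(-pH+C\Lambda+C\Big(|\nabla P|+\frac\Lambda{\sqrt{1+q}}\Big)\big(|\nabla\ell|+\sqrt H\big)\Big).
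\]
So \eqref{hyp} holds with $Y=C\int W\Lambda^2/(1+q)$. By Young's inequality, $Y\le C\int W+C\int\Lambda^{2p}$. By Step 1 and \eqref{ode}, we have $Z'\le-cZ^{1+1/p}+CZ+C$ for $t\ge\delta/2$. Thus $q$ is bounded in every $L^p$ for $t\ge3\delta/4$.

\emph{Step 3.} Since $|\nabla F|_\om^2\le Tq$, the function $F$ is bounded in every $W^{1,p}(\om)$. Theorem \ref{MA}(iii) bounds $\vphi-\sup\vphi$ in $C^{2,\gamma}$. As $F$ is bounded, the metrics are uniformly equivalent to $\om$.

Since $\partial_t\vphi$ is bounded, interpolation shows that $\om_\vphi$ is also H\"older continuous in time. The parabolic Schauder estimate for the equation of $F$ in \eqref{evol} bounds $F$ in $C^{2,\gamma'}$. Elliptic regularity for $\om_\vphi^n=e^F\om^n$ then bounds $\vphi-\sup\vphi$ in $C^{4,\gamma'}$. Repeating this argument gives all derivatives for $t\ge\delta$.

Finally, suppose that $t_*<\infty$. By \eqref{Jgrowth} we may apply these estimates on a last interval of length at most one. Then $\vphi(t)$ converges smoothly to an element of $\cH$ as $t\to t_*$, and Theorem \ref{short} extends the flow. This is a contradiction.
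\end{proof}

\section{Exponential convergence}\label{EC}
In this section we assume that $\om\in\cC$.

\subsection{Choice of holomorphic transformations}
\begin{lem}\label{loj}
Every metric in $\cC$ has a $C^\infty$ neighborhood on which $\nu\le C\cD$.
\end{lem}
\begin{proof}
We may take this metric to be $\om$. Let $\mathfrak k$ be the finite dimensional space of real functions $u$ of mean zero such that $\nabla^{1,0}u$ is holomorphic. For $u\in\mathfrak k$ let $g_u\in\Aut_0(M)$ be the time one map of the gradient of $u$. Write $g_u^*\om=\om_{\rho_u}$, with $\rho_u$ of mean zero. The derivative of $u\mapsto\rho_u$ at $0$ is a nonzero multiple of the identity.

The metric $g_u^*\om_\psi$ has potential $\rho_u+\psi\circ g_u$. If $\psi$ is small in $C^3$, the inverse function theorem gives a small $u$ for which this potential is $L^2$-orthogonal to $\mathfrak k$. Both $\nu$ and $\cD$ are invariant. So we may assume that $\psi$ is small in $C^2$ and orthogonal to $\mathfrak k\oplus\mathbb R$.

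Let $m(s)=\nu(s\psi)$. Then $m(0)=m'(0)=0$. Mabuchi's second variation formula and the ellipticity of the Lichnerowicz operator give
\[
m''(0)=\int|\bar\partial\nabla^{1,0}\psi|^2\om^n\ge2c\|\psi\|^2_{W^{2,2}} .
\]
By \eqref{cJ}, $\nu(\psi)$ is the integral of a smooth function of $(x,\psi,\ddc\psi)$. Hence $|m''(s)-m''(0)|\le C\|\psi\|_{C^2}\|\psi\|^2_{W^{2,2}}$, and $m''\ge c\|\psi\|^2_{W^{2,2}}$ on $[0,1]$. It follows that
\[
\max\big(\nu(\psi),\,c\|\psi\|^2_{W^{2,2}}\big)\le m'(1)=\int\psi\,\Delta_\psi(F+P)\,\om_\psi^n\le C\|\psi\|_{W^{2,2}}\cD(\psi)^{1/2}.
\]
So $\|\psi\|_{W^{2,2}}\le C\cD^{1/2}$, and then $\nu(\psi)\le C\cD(\psi)$.
\end{proof}

\subsection{Uniform decay}
\begin{prop}\label{conv}
Let $\vphi(0)\in\cH$ with $\nu(\vphi(0))\le N$. Then $\om_{\vphi(t)}$ converges exponentially in every $C^l$ to some $\om_\infty\in\cC$, and
\begin{equation}\label{length}
\int_0^\infty\cD(\vphi(t))^{1/2}dt\le C_N\,\nu(\vphi(0))^{1/2}.
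\end{equation}
\end{prop}
\begin{proof}
Let $t\ge1$. Since $\nu$ decreases, Theorem \ref{BB}(ii) gives $g_t\in\Aut_0(M)$ with $I(\om,g_t^*\om_{\vphi(t-1)})\le C_N$. We pull the flow back by $g_t$ and restart it at time $t-1$. By Proposition \ref{smooth}, the metric $g_t^*\om_{\vphi(t)}$ lies in a $C^\infty$-compact set of K\"ahler metrics that depends only on $N$.

On this set $\nu\le C_N\cD$. Near $\cC$ this is Lemma \ref{loj}, and away from $\cC$ the function $\cD$ has a positive lower bound. By invariance, $\frac{d\nu}{dt}=-\cD\le-\nu/C_N$ for $t\ge1$. Hence
\[
\int_t^{t+1}\cD\le\nu(\vphi(t))\le e^{-(t-1)/C_N}\nu(\vphi(0))\qquad(t\ge0).
\]
The Cauchy--Schwarz inequality and summation over integer $t$ give \eqref{length}.

The normalized potential $\hat\vphi=\vphi-E(\vphi)$ has time derivative $f=F+P-\Ent$, which has mean zero for $\om_\vphi^n$. For $t\ge1$, the metrics $\om_{\vphi(t)}$ have uniformly bounded geometry and $|\nabla f|$ is bounded, because these statements are invariant under $g_t$. The Poincar\'e inequality and interpolation give $\|f\|\le C\cD^{1/(2n+2)}$. So $\int_t^{t+1}\|f\|$ decays exponentially, and $\hat\vphi(t)$ converges exponentially in $C^0$.

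In particular $J(\vphi(t))$ is bounded without any pull-back. Proposition \ref{smooth} then bounds $\hat\vphi(t)$ in every $C^l$, and bounds $\om_{\vphi(t)}$ from below. By interpolation the convergence is exponential in every $C^l$. The limit has $\nu=0$, so it lies in $\cC$.
\end{proof}

\section{Weak flow}\label{WF}
\begin{proof}[Proof of Theorem \ref{weak}]
Choose $\vphi_0^j\in\cH$ decreasing to $\vphi_0$. Then $E(\vphi_0^j)\to E(\vphi_0)$ and $J(\vphi_0^j)\to J(\vphi_0)$. Let $\vphi^j(t)$ be the corresponding flows.

We have $\int F_+\om^n\le\int e^F\om^n=1$. So Lemma \ref{Pbound} and \eqref{Jgrowth} bound $\int(\partial_t\vphi^j)_+\om^n$ on bounded time intervals. With \eqref{evol}, on such intervals we get
\begin{equation}\label{initial}
\int\big(\vphi^j(t)-\vphi^j_0\big)_+\om^n\le Ct,\qquad E(\vphi^j(t))\ge E(\vphi_0).
\end{equation}
These inequalities bound $\sup\vphi^j(t)$ from both sides. By \eqref{Jgrowth} and Proposition \ref{smooth}, $\vphi^j$ and $\partial_t\vphi^j$ are bounded in every $C^l(M)$ on compact subintervals of $(0,\infty)$. A subsequence therefore converges to a smooth solution $\vphi(t)$. It inherits the estimates in (i), and it satisfies \eqref{initial} with $\vphi_0$ in place of $\vphi_0^j$.

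The family $\{\vphi(t)\}_{0<t\le1}$ is precompact in $L^1$. Let $\vphi_*$ be the limit along some sequence $t_i\to0$. By \eqref{initial} and the upper semicontinuity of $E$,
\[
\vphi_*\le\vphi_0,\qquad E(\vphi_*)\ge\limsup E(\vphi(t_i))\ge\liminf E(\vphi(t_i))\ge E(\vphi_0).
\]
By Theorem \ref{d1}, $\vphi_*=\vphi_0$ and $E(\vphi(t_i))\to E(\vphi_0)$. Hence $\vphi(t)\to\vphi_0$ in $d_1$.

For (ii), take a cscK metric as reference, and apply Proposition \ref{conv} to the flow starting at time $1$.
\end{proof}

\section{Sharp stability}\label{SS}
Assume again that $\om\in\cC$.

\begin{lem}\label{quad}
For all $\vphi\in\cH$ we have $|\cJ(\vphi)|\le CI(\vphi)$ and $I(\vphi)\le C\Ent(\vphi)$.
\end{lem}
\begin{proof}
Since $\as\,\om^n=n\Ric(\om)\wedge\om^{n-1}$, the inner integral in \eqref{cJ} equals
\[
\int\vphi\,\big(\as\,(\om_{s\vphi}^n-\om^n)-n\Ric(\om)\wedge(\om_{s\vphi}^{n-1}-\om^{n-1})\big).
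\]
Integrate by parts, and use $-A\om\le\Ric(\om)\le A\om$ and $\om_{s\vphi}\le\om+\om_\vphi$. Every resulting term is bounded by $CI(\vphi)$.

For the second inequality, normalize $\int\vphi\,\om^n=0$. Then $I=-\int\vphi\,\om_\vphi^n$, and the Sobolev inequality gives $\|\vphi\|^2_{L^{2n/(n-1)}(\om)}\le CI$. By Theorem \ref{MT}, $\|e^{a|\vphi|}\|_{L^n(\om)}\le C$ for all small $a>0$. Jensen's inequality, the bound $e^x\le1+x+x^2e^{|x|}$ and H\"older's inequality give
\[
aI\le\Ent+\log\int e^{-a\vphi}\om^n\le\Ent+a^2\int\vphi^2e^{a|\vphi|}\om^n\le\Ent+Ca^2I .
\]
It remains to take $a$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
We claim that for each $\vphi\in\cH$ there is $g\in\Aut_0(M)$ with
\begin{equation}\label{claim}
I(\om,g^*\om_\vphi)\le C\nu(\vphi).
\end{equation}
If $\nu(\vphi)\ge1$, this is Theorem \ref{BB}(ii).

If $\nu(\vphi)\le1$, run the flow from $\vphi$, and let $\om_\infty$ be its limit. Write $\om_{\vphi(t)}=\om_\infty+\ddc\psi(t)$, and put $\Theta(t)=(I-J)(\om_\infty,\om_{\vphi(t)})$. Then
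\[
|\Theta'|=\Big|\int\psi\,\Delta_\vphi(F+P)\,\om_\vphi^n\Big|\le\Big(\int|\nabla\psi|^2_{\om_\vphi}\om_\vphi^n\Big)^{1/2}\cD^{1/2}\le\big(n(n+1)\Theta\,\cD\big)^{1/2}.
\]
Since $\Theta(t)\to0$, the estimate \eqref{length} with $N=1$ gives $\Theta(0)^{1/2}\le C\nu(\vphi)^{1/2}$. By Theorem \ref{BB}(i), $g^*\om_\infty=\om$ for some $g$. Therefore $I(\om,g^*\om_\vphi)=I(\om_\infty,\om_\vphi)\le(n+1)\Theta(0)$, which proves \eqref{claim}. This is the second assertion of the theorem.

Let $\vphi^g$ be a potential of $g^*\om_\vphi$. Then $\nu(\vphi^g)=\nu(\vphi)$, and $\Ent_\cC(\vphi)=\inf_g\Ent(\vphi^g)$ because $\cC$ is the orbit of $\om$. For the $g$ in \eqref{claim}, Lemma \ref{quad} gives
\[
\Ent(\vphi^g)=\nu(\vphi)-\cJ(\vphi^g)\le C\nu(\vphi).
\]
For every $g$, the same lemma gives $\nu(\vphi)\le\Ent(\vphi^g)+CI(\vphi^g)\le C\Ent(\vphi^g)$. Taking the infimum over $g$ completes the proof.
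\end{proof}

\begin{proof}[Proof of Corollary \ref{almost}]
By \eqref{claim}, after a pull-back we may assume that $I=I(\vphi)\le C\nu(\vphi)$. Normalize $\int\vphi\,\om^n=0$. The Poincar\'e inequality gives $\int|\vphi|\om^n\le C\sqrt I$, and integration by parts gives $\int|\vphi|(\om_\vphi^n-\om^n)\le I$. So $d_1(0,\vphi)\le C(\sqrt I+I)$ by Theorem \ref{d1}. Theorem \ref{BB}(iii) now yields
\[
\nu(\vphi)\le C\|S_\vphi-\as\|\big(\nu(\vphi)^{1/2}+\nu(\vphi)\big).
\]
If $C\eps_0\le\frac12$, then $\nu(\vphi)\le4C^2\|S_\vphi-\as\|^2$. The corollary follows from Theorem \ref{stab}.
\end{proof}

\end{document}
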